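\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\uH}{\mathrm H}
\newcommand{\ff}{\mathrm f}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
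\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\half}{\tfrac12}
\newcommand{\ca}[1]{{}^{a}\!#1}

\begin{document}

\title[Central Rankin--Selberg values over number fields]{Galois conjugation of central Rankin--Selberg values over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\rho$ be regular algebraic cuspidal representations of $\GL_n$ and $\GL_m$ over an arbitrary number field, and suppose that the centre of their Rankin--Selberg $L$-function is critical. Under a spacing condition on the weights, which holds if $\pi$ and $\rho$ are superregular, we prove that the vanishing of the central value is invariant under $\Aut(\C)$, and that cross ratios of central values are algebraic and Galois equivariant. There is no hypothesis of self-duality, and none on the ranks or on the relative position of the two weights. In particular the centre may be the only critical point. The proof constructs a rational pairing between two Eisenstein classes, on $\GL_N$ and $\GL_{N-1}$, using cohomology relative to a part of the Borel--Serre boundary. In arbitrary weights, the same pairing reduces Galois invariance to the non-vanishing of twists by characters.
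\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a pure motive of odd weight over a number field $F$, with coefficients in another number field. Each complex embedding of the coefficients gives an $L$-function, for which the centre of the functional equation is a critical point. Deligne's conjectures \cite[2.7, 2.8]{De} predict that the central values, divided by suitable periods, are permuted by $\Aut(\C)$. Thus if one of them vanishes, all should vanish. Following Gross, Deligne also predicts that the orders of vanishing agree.

We consider the automorphic version of this problem for tensor products. Write $\pi[s]=\pi\otimes|\det|^s$. We call a unitary cuspidal representation $\pi$ of $\GL_n(\A_F)$ \emph{regular} if $\pi$ or $\pi[\half]$ is regular algebraic in the sense of \cite{Cl}. For each embedding $\iota\colon F\to\C$, its infinitesimal character is then a set $E_\iota(\pi)$ of $n$ distinct numbers, the \emph{exponents} of $\pi$. They all lie in one class $\delta(\pi)\in\half\Z/\Z$. Each $a\in\Aut(\C)$ gives another regular representation $\ca\pi$. We say that a pair $(\pi,\rho)$ of regular representations is \emph{odd} if $\delta(\pi)\ne\delta(\rho)$. The point $\half$ is then critical for $L(s,\pi\times\rho^\vee)$, and one expects
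\begin{equation}\tag{$*$}\label{star}
L(\half,\pi\times\rho^\vee)=0\iff L(\half,\ca\pi\times\ca\rho^\vee)=0
\qquad\text{for all }a\in\Aut(\C).
\end{equation}

Clozel, Kret and Ta\"ibi \cite{CKT}, extending \cite{CK} and work of M\oe glin, have proved \eqref{star} over every number field under three assumptions. The representations must be self-dual, or conjugate self-dual, of opposite types; $\pi$ must be superregular; and the pair must be \emph{disjoint}, meaning that
\[
|p-q|\neq\half\qquad\text{for all $\iota$, all $p\in E_\iota(\pi)$ and all $q\in E_\iota(\rho)$.}
\]
They read the central value in the constant term of an Eisenstein series, as do Harder and Raghuram over totally real fields \cite{HR} and Raghuram over totally imaginary fields \cite{Ra}. Disjointness is essential for this method: without it the Eisenstein series has singular infinitesimal character and gives no cohomology class. The condition says exactly that $\frac32$ is also critical.

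When the centre is the only critical point, the known results over general fields come from modular symbols. They require that the exponents of $\pi$ and $\rho$ interlace, which forces $|n-m|\le1$ (see \cite{LLS,JLLS} and the references there), or that $\rho$ be a character and $\pi$ have a Shalika model \cite{GR,JST}. For conjugate self-dual representations over CM fields one can also use Shimura varieties, as in \cite{GHL}.

In this article we treat all ranks and all relative positions of the exponents, over any $F$, without self-duality. We say that an odd pair $(\pi,\rho)$ is \emph{spaced} if the following holds for each $\iota$.
\begin{quote}
Arrange $E_\iota(\pi)\cup E_\iota(\rho)$ in decreasing order. If two neighbours $x>y$ both belong to $E_\iota(\pi)$, or both to $E_\iota(\rho)$, then $x-y\ge2$. If $F$ contains no CM field, we also require $(x,y)\ne(1,-1)$.
\end{quote}
Call a representation \emph{superregular} if its consecutive exponents differ by at least $2$ and are never $(1,-1)$; for the self-dual representations of even degree this is the notion of \cite{CKT}. Every odd pair of superregular representations is spaced. So is every odd pair with interlacing exponents.

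\begin{thmx}[\S\ref{ss:AB}]\label{thm:A}
Let $F$ be any number field, and let $(\pi,\rho)$ be a spaced pair on $\GL_n(\A_F)\times\GL_m(\A_F)$. Then \eqref{star} holds.
\end{thmx}

For example, take cusp forms on $\GL_2(\A_F)$ of parallel weights $3$ and $4$, and suppose that their fourth and third symmetric powers, respectively, are cuspidal. The exponents of these powers are $\{0,\pm2,\pm4\}$ and $\{\pm\frac32,\pm\frac92\}$. This pair is spaced, but it is neither disjoint nor interlacing.

The method also controls the non-zero values. Deligne's period for a tensor product is a product of a period of each factor, so it cancels in a cross ratio. The resulting prediction was formulated by Chen \cite[Conjecture 1.1]{Ch}. He proved it for $F=\Q$ and $nm$ even, under regularity conditions which guarantee non-central critical points.

\begin{thmx}[\S\ref{ss:AB}]\label{thm:B}
Let $(\pi,\rho)$ be a spaced pair, and let $\pi',\rho'$ be regular, with $\pi'_\infty\simeq\pi_\infty$ and $\rho'_\infty\simeq\rho_\infty$. Suppose that the denominator of
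\[
R(\pi,\pi';\rho,\rho')=
\frac{L(\half,\pi\times\rho^\vee)\,L(\half,\pi'\times\rho'^\vee)}
{L(\half,\pi\times\rho'^\vee)\,L(\half,\pi'\times\rho^\vee)}
\]
is non-zero. Then $a\big(R(\pi,\pi';\rho,\rho')\big)=R(\ca\pi,\ca\pi';\ca\rho,\ca\rho')$ for all $a\in\Aut(\C)$. In particular this ratio is algebraic.
\end{thmx}

A disjoint pair need not be spaced. For completeness we also treat such pairs. Here the argument is that of Harder and Raghuram, and we only observe that the part of it concerning vanishing works over every field.

\begin{thmx}[\S\ref{s:disjoint}]\label{thm:C}
Over any number field, \eqref{star} holds for every odd disjoint pair.
\end{thmx}

Thus for regular representations, self-duality can be dropped from the vanishing theorems of \cite{CKT}, and either disjointness or superregularity of the two factors is enough by itself. For the remaining weights we have a conditional result. Consider the following expected property of a number field $k$.
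\begin{quote}
$\mathrm{NV}(k)$: for any finite set of unitary cuspidal representations $\pi_i$ of general linear groups over $k$, there is a Hecke character $\chi$ of finite order such that all $L(\half,\pi_i\otimes\chi)$ are non-zero.
\end{quote}

\begin{thmx}[\S\ref{ss:D}]\label{thm:D}
Assume $\mathrm{NV}(F)$ and $\mathrm{NV}(F(\sqrt{-1}))$. Then \eqref{star} holds for every odd pair over $F$.
\end{thmx}

\bigskip

The proof of Theorem~\ref{thm:A} has the following steps.
\begin{enumerate}
\item We add Hecke characters or dihedral representations to $\pi$ and to $\rho$, and obtain isobaric sums $\Pi$ on $\GL_N$ and $\Sigma$ on $\GL_{N-1}$ with interlacing exponents. The added terms are twisted by real powers of $|\det|$. All factors of $L(\half,\Pi\times\Sigma^\vee)$ other than $L(\half,\pi\times\rho^\vee)$ are then values outside the open critical strip, and are non-zero.
\item The representations $\Pi$ and $\Sigma^\vee$ give spaces of Eisenstein classes, compatibly with $\Aut(\C)$.
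\item These classes do not have compact support, so the usual modular symbol is not defined. However, the cycle attached to $\GL_{N-1}$ approaches only an open part $U$ of the Borel--Serre boundary, defined by a condition at one finite place $v$. Classes relative to $U$ can therefore be integrated.
\item As a representation of $\GL_{N-1}(F_v)$, the relevant part of the cohomology of $U$ has no constituent in common with $\Sigma_v$. Hence enough classes lift to relative classes, and the choice of lift does not matter.
\item The resulting pairing commutes with $\Aut(\C)$, and it equals $L(\half,\Pi\times\Sigma^\vee)$ times a non-zero bilinear form.
\end{enumerate}

\noindent\textbf{Remark.} Several ingredients have precedents. Mahnkopf \cite{Ma} put an Eisenstein series with auxiliary summands on the smaller group. Auxiliary Hecke characters are used to reach interlacing position in \cite{GHL}, and Chen \cite{Ch} uses non-unitary twists to avoid auxiliary central values. In these works the representation of the larger group is cuspidal. Analytically regularized periods of two Eisenstein series were studied by Ichino and Yamana \cite{IY}. Step (4) is related to the way in which Lindenstrauss and Venkatesh \cite{LV} remove Eisenstein contributions by Hecke operators. Our main new tool is the rational pairing of Sections~\ref{s:boundary} and~\ref{s:pairing}.

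\medskip

\noindent\textbf{Caveat.} We do not prove the full conjecture of Deligne and Gross. We obtain nothing about the order of a zero, and for a pair which is neither spaced nor disjoint we have only the conditional Theorem~\ref{thm:D}. Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:D} use the non-vanishing of an archimedean modular symbol. This is due to Sun \cite{Su} in the tempered case; we need the extension proved in the preprint of Jin, Liu and Sun \cite{JLS}, recalled as Theorem~\ref{thm:JLS}. The endoscopic classification is not used.

\section{Exponents and the action of $\Aut(\C)$}

Write $\A=\A_F=F_\infty\times\A_\ff$. Let $\pi$ be regular. By the purity lemma \cite[Lemme 4.9]{Cl}, $\pi_\infty$ is tempered. At the place defined by $\iota$, the restriction of its parameter to $\C^\times$ is the sum of the characters $(z/\bar z)^p$ with $p\in E_\iota(\pi)$. In particular $E_{\bar\iota}(\pi)=-E_\iota(\pi)$.

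Let $c(\pi_v)$ be the Satake parameter at an unramified place, and $q_v$ the cardinality of the residue field. By \cite[Th\'eor\`eme 3.13]{Cl} there is a unique regular representation $\ca\pi$ with
\begin{equation}\label{eq:conj}
q_v^{\delta(\pi)}c(\ca\pi_v)=a\big(q_v^{\delta(\pi)}c(\pi_v)\big),
\qquad E_\iota(\ca\pi)=E_{a^{-1}\iota}(\pi).
\end{equation}
It is denoted $\tilde a(\pi)$ in \cite{CKT}. The operation $\pi\mapsto\ca\pi$ commutes with contragredients. Let $F_1$ be the largest subfield of $F$ which is totally real or CM; for us a CM field is totally imaginary. Then $E_\iota(\pi)$ depends only on $\iota|_{F_1}$. For these facts see \cite[\S8]{CKT}.

We call a regular representation \emph{elementary} if it is a Hecke character, or is automorphically induced from a Hecke character of a quadratic extension. Elementary representations are tempered at all places, and their conjugates are elementary.

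We write $L$ for the Euler product over all finite places and $\Lambda$ for the completed $L$-function. For an odd pair, the archimedean factor at $\half$ is finite, is non-zero, and depends only on the exponents. We use the following facts about regular $\pi$ and $\rho$.
\begin{enumerate}
\item[(F1)] If $\pi\not\simeq\rho$, then $\Lambda(s,\pi\times\rho^\vee)$ is entire and has no zero outside the strip $0<\Re s<1$ (\cite[Appendice]{MW1}, \cite{Sh}).
\item[(F2)] The eigenvalues $x$ of $c(\pi_v)$ satisfy $q_v^{-1/2}<|x|<q_v^{1/2}$. The cuspidal support of an automorphic representation of a general linear group is determined by almost all of its Satake parameters \cite{JS}.
\item[(F3)] The normalized intertwining operator on the representation induced from $\pi_v[s]\otimes\rho_v$ is holomorphic and non-zero for $\Re s\ge0$ \cite[Proposition I.10]{MW1}.
\end{enumerate}
Since $|\det c(\pi_v)|=1$, the bound in (F2) has the following consequence at every place where $\pi$ and $\rho$ are unramified:
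\begin{equation}\label{eq:JS}
c(\pi_v[\pm\half])\text{ has an eigenvalue which is not an eigenvalue of }c(\rho_v).
\end{equation}
The same eigenvalue works for all $\rho$.

\section{Eisenstein classes of minimal degree}\label{s:eis}

\subsection{Data}
Let $G=\GL_N$ over $F$.

\begin{definition}\label{def:datum}
A \emph{datum} of rank $N$ is a finite family $\tau=(\pi_i,u_i)_i$, where $\pi_i$ is a regular representation of $\GL_{n_i}(\A)$, $\sum n_i=N$ and $u_i\in\half\Z$, subject to two conditions for each $\iota$.
\begin{enumerate}
\item The sets $E_\iota(\pi_i)$ are pairwise disjoint. Let $x_{\iota,1}>\dots>x_{\iota,N}$ be the elements of their union, and put $y_{\iota,j}=x_{\iota,j}+u_i$ when $x_{\iota,j}\in E_\iota(\pi_i)$.
\item We have $y_{\iota,1}>\dots>y_{\iota,N}$, and these numbers lie in $\frac{N-1}2+\Z$.
\end{enumerate}
\end{definition}

By (1), the $\pi_i$ are pairwise non-isomorphic. Applying (2) to $\iota$ and to $\bar\iota$ gives
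\begin{equation}\label{eq:small}
|u_i-u_k|<|x-x'|\qquad\text{for distinct }x\in E_\iota(\pi_i),\ x'\in E_\iota(\pi_k).
\end{equation}
Order the family so that $u_1\ge u_2\ge\cdots$. Let $P_\tau$ be the corresponding standard parabolic subgroup, and put
\[
I=I(\tau)=\ind_{P_\tau}^G\big(\pi_1[u_1]\otimes\pi_2[u_2]\otimes\cdots\big)=I_\infty\otimes I_\ff .
\]
Here $\ind$ denotes normalized induction, with $K$-finite vectors at infinity; $\Ind$ will denote unnormalized induction. Let $V=\bigotimes_\iota V_\iota$ be the irreducible algebraic representation of $G(F\otimes_\Q\C)$ whose dual has infinitesimal character $(y_{\iota,j})$.

For an archimedean place $w$, let $K_w$ be $\mathrm{SO}(N)$ or $\mathrm U(N)$. Put $b_w=\lfloor N^2/4\rfloor$ if $w$ is real and $b_w=N(N-1)/2$ if $w$ is complex. Let $K_\infty=\prod K_w$ and $b=\sum b_w$.

\begin{lemma}\label{lem:arch}
The representation $I_w$ is irreducible and generic. The space $\uH^j(\g_w,\R_{>0}K_w;I_w\otimes V_w)$ is zero for $j<b_w$. For $j=b_w$ it is non-zero and multiplicity free under $\pi_0(G(F_w))$.
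\end{lemma}

\begin{proof}
The representation $I_w$ is a standard module. Let $\phi$ be its parameter. Apart from $N$ trivial characters, the restriction of $\phi\otimes\phi^\vee$ to $\C^\times$ consists of characters $(z/\bar z)^d(z\bar z)^e$ with $|e|<|d|$, by \eqref{eq:small}. These give factors $\Gamma_\C(s+e+|d|)$. So $L(s,\phi\otimes\phi^\vee)$ is finite at $s=1$, which is the usual criterion for a standard module to be irreducible and generic.

If $w$ is complex, $I_w$ is induced from the characters $z^{y_{\iota,j}}\bar z^{\,y_{\bar\iota,N+1-j}}$. If $w$ is real, it is induced from the essentially square-integrable representations of $\GL_2(\R)$ with infinitesimal characters $(y_{\iota,j},y_{\iota,N+1-j})$, together with one character if $N$ is odd. These are the generic cohomological representations. Their cohomology is given by Delorme's lemma \cite[III.3.3]{BW} and is recorded in \cite[\S1.1]{JLS}.
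\end{proof}

For each $w$, choose a $\pi_0(G(F_w))$-stable space of cocycles mapping isomorphically onto this cohomology in degree $b_w$. Let $\cC$ be the tensor product of these spaces. Embed $\R_{>0}$ diagonally in the centre of $G(F_\infty)$, and write $\uH^j(B)$ for $\uH^j(\g,\R_{>0}K_\infty;B\otimes V)$ when $B$ is a $(\g,K_\infty)$-module. By the K\"unneth formula,
\begin{equation}\label{eq:low}
\uH^j(I)=0\quad(j<b),\qquad \uH^b(I)=\cC\otimes I_\ff .
\end{equation}

\subsection{Cohomology}
Put $\cX=G(F_\infty)/\R_{>0}K_\infty$. For a neat compact open subgroup $K=\prod K_v$ of $G(\A_\ff)$, put
\[
X_K=G(F)\backslash\big(\cX\times G(\A_\ff)/K\big),\qquad
\uH^\bullet(X,V)=\varinjlim_K\uH^\bullet(X_K,V).
\]
We shall meet several such limits of finite-dimensional Hecke modules. In each, the \emph{$\tau$-part}, denoted by a subscript $\tau$, consists of the generalized eigenvectors of the spherical Hecke algebra outside a sufficiently large finite set of places, with the eigenvalues of $I$. Taking $\tau$-parts is exact.

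\begin{proposition}\label{prop:eis}
The Eisenstein series attached to $\bigotimes\pi_i[s_i]$ is holomorphic at $(s_i)=(u_i)$. Its value is an equivariant map $\Eis$ from $I$ to automorphic forms, whose Whittaker coefficient is not identically zero. This map induces an isomorphism
\[
\cC\otimes I_\ff\xrightarrow{\ \sim\ }\uH^b(X,V)_\tau .
\]
\end{proposition}

\begin{proof}
The singularities of the Eisenstein series are those of its cuspidal constant terms. These are composites of intertwining operators of rank one, for $\pi_i[s]\otimes\pi_k$ with $i<k$ and $s$ near $u_i-u_k\ge0$. Up to an $\varepsilon$-factor, such an operator is the product of the normalized local operators and of
\[
\Lambda(s,\pi_i\times\pi_k^\vee)/\Lambda(s+1,\pi_i\times\pi_k^\vee).
\]
It is holomorphic by (F1) and (F3).

By \cite{Sh}, the Whittaker coefficient is the product of the local Jacquet integrals over a finite set $S$, divided by $\prod_{i<k}L^S(1+u_i-u_k,\pi_i\times\pi_k^\vee)$. The Jacquet integrals are non-zero functionals, and the denominator is finite by (F1). So the coefficient is not identically zero.

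By Franke's theorem \cite[Theorem 18]{Fr} and (F2), we have $\uH^\bullet(X,V)_\tau=\uH^\bullet(\cA_\tau)$. Here $\cA_\tau$ is the space of automorphic forms with cuspidal support $\bigotimes\pi_i[u_i]$ on which $\R_{>0}$ acts by a character. This space is spanned by the Taylor coefficients of our Eisenstein series \cite[\S1]{FS}. Thus it is a quotient of
\[
\ind_{P_\tau}^G\Big(\bigotimes\pi_i[u_i]\otimes\cP\Big),
\]
where $\cP$ is the space of polynomial functions on $\mathfrak a=\mathfrak a_{P_\tau}/\mathfrak a_G$. The quotient map is injective. Indeed, the inducing section is one term of the constant term along $P_\tau$, and the other terms belong to different cuspidal representations of the Levi subgroup, because the $\pi_i$ are distinct.

The degree of polynomials gives an exhaustive filtration of $\cA_\tau$ whose graded pieces are sums of copies of $I$. By \eqref{eq:low}, $\uH^j(\cA_\tau)=0$ for $j<b$. Now $\mathfrak a$ acts on $\cA_\tau$ by differentiating polynomials. The Koszul resolution
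\[
0\to I\to\cA_\tau\to\cA_\tau\otimes\mathfrak a^*\to\cA_\tau\otimes\wedge^2\mathfrak a^*\to\cdots
\]
therefore identifies $\uH^b(I)$ with the subspace of $\uH^b(\cA_\tau)$ killed by $\mathfrak a$.

It remains to see that $\mathfrak a$ acts by zero. The infinitesimal character of $I$ is regular, so the map sending $(s_i)$ to the infinitesimal character of the induced representation is an immersion at $(u_i)$. Hence, on any given step of the filtration, an element of $\mathfrak a$ acts as an element of the centre of $U(\g)$ which kills $I$. Such an element acts by zero on cohomology, by Wigner's lemma \cite[I.4]{BW}.
\end{proof}

\subsection{Conjugation}
By \eqref{eq:conj}, the family $\ca\tau=(\ca\pi_i,u_i)_i$ is again a datum. Its coefficient module $\ca V$ has the factor $V_{a^{-1}\iota}$ at $\iota$. The $\Q$-structures of the algebraic representations of $\GL_N$ give an $a$-linear bijection $V\to\ca V$ which commutes with $G(F)$. It induces $a$-linear bijections, also denoted $a$, on all the sheaf cohomology groups that we consider. On $\uH^\bullet(X,V)$ this map commutes with $G(\A_\ff)$ and with $\pi_0(G(F_\infty))$.

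The eigenvalues of the rational Hecke algebra on the spherical vector of $I_v$ are the symmetric Laurent polynomials, with rational coefficients, in $q_v^{(N-1)/2}c(I_v)$. Since $\frac{N-1}2-u_i\equiv\delta(\pi_i)$ modulo $\Z$, formula \eqref{eq:conj} shows that $a$ carries $\tau$-parts onto $\ca\tau$-parts.

\section{Disjoint pairs}\label{s:disjoint}

We prove Theorem~\ref{thm:C}; this section is not used later. Let $(\pi,\rho)$ be odd and disjoint, and put $N=n+m$. The exponents of $\pi$ are at distance at least $\frac32$ from those of $\rho$. So for one of the two values $u\in\{0,\half\}$, the family $\tau=\big((\pi,u+\half),(\rho,u)\big)$ is a datum.

Let $Q$ be the standard parabolic subgroup of type $(m,n)$. Put $\mu=\rho[u]\otimes\pi[u+\half]$ and $I^-=\ind_Q^G\mu$. Restrict $\uH^b(X,V)_\tau$ to the Borel--Serre faces of type $Q$, and project onto the summand on which the spherical Hecke algebra of the Levi subgroup has the eigenvalues of $\delta_Q^{1/2}\mu$, where $\delta_Q$ is the modulus character. Call the resulting map $r_\tau$. Restriction commutes with $a$. So does the projection, by \eqref{eq:conj}, because $\delta_Q^{1/2}\mu$ is algebraic. Thus $r_\tau=0$ if and only if $r_{\ca\tau}=0$.

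Restriction to a face is computed by the constant term (see \cite[\S3]{CKT}). By Proposition~\ref{prop:eis} and Franke's theorem for the Levi subgroup, $r_\tau$ is the composite
\[
\uH^b(I)\longrightarrow\uH^b(I^-)\longrightarrow\uH^b\big(\ind_Q^G(\mu\otimes\cP)\big),
\]
where the first arrow comes from the global intertwining operator. By Lemma~\ref{lem:arch} we have $I^-_\infty\simeq I_\infty$. Hence $\uH^{b-1}(I^-)=0$, and the second arrow is injective.

Up to a non-zero constant, the intertwining operator is $\Lambda(\half,\pi\times\rho^\vee)$ times the product of the normalized local operators. These are non-zero by (F3), and at infinity they are isomorphisms by irreducibility. Therefore $r_\tau=0$ if and only if $L(\half,\pi\times\rho^\vee)=0$. The same holds for $\ca\tau$, and Theorem~\ref{thm:C} follows.

\section{The special part of the boundary}\label{s:boundary}

\subsection{Admissible pairs}
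Let $N\ge2$. We view $H=\GL_{N-1}$ as the subgroup of $G$ which fixes the last basis vector $e_N$ and preserves $F^{N-1}=\langle e_1,\dots,e_{N-1}\rangle$.

\begin{definition}\label{def:adm}
Let $\tau=(\pi_i,u_i)_i$ and $\sigma=(\rho_k,t_k)_k$ be data of ranks $N$ and $N-1$, with associated numbers $y_{\iota,j}$ and $y'_{\iota,j}$. The pair $(\tau,\sigma)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For each $\iota$ we have $y_{\iota,1}>y'_{\iota,1}>y_{\iota,2}>\dots>y'_{\iota,N-1}>y_{\iota,N}$.
\item[(A2)] Each datum has at most one member which is not elementary.
\item[(A3)] There is a finite place $v$, unramified for all members, such that for every $i$ and each sign, $c(\pi_{i,v}[u_i\pm\half])$ has an eigenvalue which does not occur in $\bigoplus_kc(\rho_{k,v}[t_k])$.
\end{enumerate}
\end{definition}

The conjugates of an admissible pair are admissible, with the same $v$. For (A3) this follows from \eqref{eq:conj}, because the exponents of $\pi_i[u_i\pm\half]$ and of $\rho_k[t_k]$ lie in the same class modulo $\Z$. Combining (A1) for $\iota$ and for $\bar\iota$ shows that the unshifted exponents also interlace. So no $\pi_i$ is isomorphic to a $\rho_k$, and by (F1) the product
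\begin{equation}\label{eq:Lambda}
\Lambda(\tau,\sigma)=\prod_{i,k}\Lambda(\half+u_i-t_k,\pi_i\times\rho_k^\vee)
\end{equation}
has finite factors.

Fix an admissible pair and a place $v$ as in (A3). We keep the notation $I,V,\cC,b$ for $\tau$. We write $I',V',\cC',b'$ for the objects attached to the dual datum $\sigma^\vee=(\rho_k^\vee,-t_k)_k$. For a neat compact open subgroup $K'\subset H(\A_\ff)$, put
\[
Y_{K'}=H(F)\backslash H(\A)/(K_\infty\cap H(F_\infty))K' .
\]
This manifold has dimension $b+b'$, and it has an orientation invariant under $H(\A_\ff)$. We have not divided by $\R_{>0}$, but this does not change the cohomology. By Proposition~\ref{prop:eis},
\[
\cH:=\uH^b(X,V)_\tau=\cC\otimes I_\ff,\qquad
\cH':=\uH^{b'}(Y,V')_{\sigma^\vee}=\cC'\otimes I'_\ff .
\]

We call a smooth representation of $H(F_v)$ \emph{negligible} if none of its irreducible subquotients has the same supercuspidal support as $I(\sigma)_v$. This property passes to subquotients and to extensions.

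\begin{lemma}\label{lem:neg}
Every $H(F_v)$-invariant bilinear form on $B\times\cH'$, with $B$ negligible, is zero.
\end{lemma}

\begin{proof}
The space $\cH'$ is a direct sum of copies of $I'_v$. On each copy, the form defines an equivariant map from $B$ to the contragredient of $I'_v$. All irreducible subquotients of this contragredient have the supercuspidal support of $I(\sigma)_v$. So the map is zero.
\end{proof}

\subsection{Special flags}
A proper non-zero subspace of $F_v^N$ is \emph{special} if it is contained in $F_v^{N-1}$ or contains $e_N$. The special subspaces form a closed $H(F_v)$-stable subset $\cS$ of the union of the Grassmannians.

The Borel--Serre compactification $\overline X_K$ is a manifold with corners \cite{BS}. A boundary point is represented by a pair $(x,g)$, where $g\in G(\A_\ff)$ and $x$ lies in the open face $e(P)$ of a proper parabolic subgroup $P$. Let $W_1\subset\dots\subset W_r$ be the flag of proper non-zero subspaces of $F^N$ with stabilizer $P$. Define $U_K$ to be the set of boundary points such that
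\[
g_v^{-1}W_j\in K_v\cS\qquad(1\le j\le r).
\]
This condition is independent of the representative, and it passes to subflags. The union of $\cX$ and of the faces of the subflags of a given flag is open. Hence $X_K^+=X_K\cup U_K$ is open in $\overline X_K$.

\begin{lemma}\label{lem:closure}
For $K'\subset K\cap H(\A_\ff)$, the natural map $\mathrm i\colon Y_{K'}\to X_K$ is proper. The closure of its image in $\overline X_K$ is contained in $X_K^+$.
\end{lemma}

\begin{proof}
By reduction theory, each point of $Y_{K'}$ has a representative $dh$. Here $d$ is diagonal with entries $d_1\ge\dots\ge d_{N-1}$ in $\R_{>0}$, and $h$ lies in a fixed compact subset of $H(\A)$. Put $d_N=1$.

Consider a sequence of such points. After passing to a subsequence, $h$ converges to some $h_0$, the order of $d_1,\dots,d_N$ is constant, and each ratio of consecutive terms in this order converges in $[1,\infty]$. If all these limits are finite, the sequence converges in $Y_{K'}$. Otherwise its image converges to a point $(x,h_{0,\ff})$ with $x\in e(P)$, where $P$ is the stabilizer of the flag obtained by cutting the ordered basis at the infinite limits. This flag consists of coordinate subspaces, all of which are special. Since $h_{0,v}\in H(F_v)$, the limit lies in $U_K$. Both assertions follow.
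\end{proof}

When $K$ shrinks, the covering maps respect the pairs $(X_K^+,U_K)$. Right translation by $H(F_v)\times G(\A_\ff^v)$ respects this system of pairs, because $\cS$ is stable under $H(F_v)$. Put
\[
\cH^+=\Big(\varinjlim_K\uH^b(X_K^+,U_K;V)\Big)_\tau,\qquad
\uH^\bullet(U,V)=\varinjlim_K\uH^\bullet(U_K,V).
\]
We obtain an exact sequence of smooth representations of $H(F_v)\times G(\A_\ff^v)$:
\begin{equation}\label{eq:exact}
\uH^{b-1}(U,V)_\tau\longrightarrow\cH^+\xrightarrow{\ x\mapsto\bar x\ }\cH\longrightarrow\uH^b(U,V)_\tau .
\end{equation}

\subsection{Supercuspidal supports}
Let $P$ be a proper standard parabolic subgroup, with flag $W_1\subset\dots\subset W_r$ and Levi subgroup $M_P$. Put
\[
\Omega_P=\{g\in G(F_v):g^{-1}W_j\in\cS\text{ for all }j\}.
\]
We say that a smooth representation $B$ of $M_P(F_v)$ is \emph{of type $\tau$} if every irreducible subquotient of $\delta_P^{-1/2}B$ has the following property: on each block of $M_P$, its supercuspidal support is the union of the supports of some of the $\pi_{i,v}[u_i]$.

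\begin{lemma}\label{lem:orbits}
Let $B$ be of type $\tau$. Then the representation of $H(F_v)$ on the restrictions to $\Omega_P$ of the sections of $\Ind_{P(F_v)}^{G(F_v)}B$ is negligible.
\end{lemma}

\begin{proof}
In a flag of special subspaces, the first $j$ members lie in $F_v^{N-1}$ and the others contain $e_N$, for a unique $j\in\{0,\dots,r\}$. For each $j$, these flags form one closed orbit of $H(F_v)$. The stabilizer is a parabolic subgroup $Q_j$ of $H$, possibly $H$ itself. Its Levi subgroup is obtained from $M_P$ by reducing the size of the block with index $j+1$ by one, and its unipotent radical acts trivially on $B$. Our representation is therefore
\[
\bigoplus_{j=0}^r\Ind_{Q_j(F_v)}^{H(F_v)}B .
\]
The character $\delta_P^{1/2}\delta_{Q_j}^{-1/2}$ equals $|\det|^{1/2}$ on the blocks before the reduced one, and $|\det|^{-1/2}$ on the blocks after it. Since $r\ge1$, there is at least one such block. So the supercuspidal support of any irreducible subquotient contains that of some $\pi_{i,v}[u_i\pm\half]$. We conclude by (A3).
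\end{proof}

\begin{proposition}\label{prop:U}
The representation $\uH^\bullet(U,V)_\tau$ of $H(F_v)$ is negligible.
\end{proposition}

\begin{proof}
Cover $U_K$ by the $N-1$ closed subsets on which the flag has a member of a given dimension. The intersections of these subsets are indexed by the proper standard parabolic subgroups $P$. Each is a manifold with corners, and so has the cohomology of its interior. This interior is the union of those components of
\[
\partial_PX_K=P(F)\backslash\big(e(P)\times G(\A_\ff)/K\big)
\]
on which $g_v^{-1}W_j\in K_v\cS$ for all $j$. The Mayer--Vietoris spectral sequence of the covering is compatible with changes of level and with translations. It is therefore enough to treat one $P$.

We have $\varinjlim_K\uH^\bullet(\partial_PX_K,V)=\Ind_{P(\A_\ff)}^{G(\A_\ff)}\cM_P$, where $\cM_P$ is the cohomology of the locally symmetric spaces of $M_P$ with coefficients in $\uH^\bullet(\mathfrak n_P,V)$; see \cite[\S3]{CKT}. By Franke's theorem and (F2), the $\tau$-part comes from the cuspidal supports for $M_P$ obtained by distributing the $\pi_i[u_i]$ among the blocks. Thus the $\tau$-part has the form $\Ind_{P(F_v)}^{G(F_v)}B$ with $B$ of type $\tau$.

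As $K_v$ shrinks, the conditions $g_v^{-1}W_j\in K_v\cS$ define a basis of neighbourhoods of $P(F_v)\backslash\Omega_P$ in the compact space $P(F_v)\backslash G(F_v)$. In the limit we obtain the germs of sections along $\Omega_P$. Since the sections are locally constant, these are their restrictions to $\Omega_P$. Now apply Lemma~\ref{lem:orbits}.
\end{proof}

\subsection{Lifting differential forms}
An element $f\in\cH=\cC\otimes I_\ff$ defines, through $\Eis$, a closed $V$-valued form $\omega_f$. Its coefficients in an invariant frame are finitely many automorphic forms $\varphi$. Let $\cH^0\subset\cH$ be the subspace on which all these coefficients satisfy the following condition.
\begin{quote}
For each proper non-zero $W\subset F^N$, the constant term of $\varphi$ along the stabilizer of $W$ vanishes at every $g\in G(\A)$ with $g_v^{-1}W\in\cS$.
\end{quote}

\begin{proposition}\label{prop:lift}
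The quotient $\cH/\cH^0$ is negligible. If $f\in\cH^0$ is fixed by $K$, then $\omega_f$ extends to a smooth form on $X_K^+$ vanishing to infinite order along $U_K$. This form defines a class $f^+\in\cH^+$ which lifts $f$, and $f\mapsto f^+$ is equivariant under $H(F_v)\times G(\A_\ff^v)$.
\end{proposition}

\begin{proof}
It is enough to impose the condition for the standard maximal parabolic subgroups $P$. The constant term $\varphi_P$ belongs to the representation induced from the automorphic forms on $M_P$ whose cuspidal support is a distribution of the $\pi_i[u_i]$ among the two blocks. Thus $\cH/\cH^0$ embeds in a finite sum of representations covered by Lemma~\ref{lem:orbits}. This proves the first assertion.

Now consider a point of $U_K$ with flag $W_1\subset\dots\subset W_r$. Let $\alpha_1,\dots,\alpha_r$ be the corresponding simple roots, viewed as functions near this point. Their inverses are the normal coordinates of the corner, and the remaining coordinates stay in a compact set. Since $\varphi$ is fixed by $K$, its constant term along the stabilizer of each $W_j$ vanishes on this neighbourhood. Approximation by constant terms \cite[I.2.10]{MW2} gives a constant $C$ such that
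\[
|\varphi|\ll_M\alpha_j^{-M}(\alpha_1\cdots\alpha_r)^C\qquad\text{for all $j$ and all $M$}.
\]
Taking the largest $\alpha_j$, we see that $\varphi$ decreases faster than every power of $(\alpha_1\cdots\alpha_r)^{-1}$. The same applies to all its derivatives by $U(\g)$. The change from invariant frames to coordinate frames, and to a flat frame of $V$, introduces only factors of polynomial growth in the $\alpha_j$. Hence $\omega_f$ extends smoothly and vanishes to infinite order along $U_K$.

Let $\mathrm j\colon X_K\to X_K^+$ be the inclusion. The smooth forms vanishing to infinite order along $U_K$ form a fine resolution of $\mathrm j_!V$. Indeed, at a boundary point, integration from the boundary along one normal coordinate is a contracting homotopy. So $\omega_f$ has a class in $\uH^b(X_K^+,U_K;V)$. This construction commutes with changes of level and with translations. In particular the class is an eigenvector for almost all Hecke operators, and it lies in the $\tau$-part.
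\end{proof}

\section{The Rankin--Selberg pairing}\label{s:pairing}

\subsection{The topological pairing}
By (A1) and the branching law, there is a non-zero $\GL_{N-1}$-invariant pairing $V_\iota\times V'_\iota\to\C$ for each $\iota$. Choose it rational over $\Q$, once and for all for each pair of highest weights. The product of these pairings is a pairing $V\times V'\to\C$ compatible with conjugation. Fix a Haar measure on $H(\A_\ff)$ giving rational volumes to compact open subgroups.

The group $\uH^b(X_K^+,U_K;V)$ is the cohomology of $X_K$ with supports in the subsets which are closed in $X_K^+$. By Lemma~\ref{lem:closure}, the inverse image of such a subset in $Y_{K'}$ is compact. We therefore have a map
\[
\mathrm i^*\colon\uH^b(X_K^+,U_K;V)\longrightarrow\uH^b_c(Y_{K'},V).
\]
For $x\in\cH^+$ and $y\in\cH'$, put
\[
\langle x,y\rangle=\operatorname{vol}(K')\int_{Y_{K'}}\mathrm i^*x\cup y ,
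\]
where $K$ and $K'$ are sufficiently small. This is an $H(\A_\ff)$-invariant bilinear form. Its definition is purely topological, so
\begin{equation}\label{eq:top}
\langle ax,ay\rangle=a\big(\langle x,y\rangle\big),
\end{equation}
where the left side is the pairing for $(\ca\tau,\ca\sigma)$.

\subsection{The local pairings}
Let $\psi$ be the standard character of $F\backslash\A$. Fix a non-zero $\psi$-Whittaker functional on $I_\infty$, depending only on its isomorphism class. By uniqueness of Whittaker functionals and Proposition~\ref{prop:eis}, the global Whittaker coefficient of $\Eis$ is the product of this functional and of a non-zero Whittaker functional on $I_\ff$. We use the latter to define the Whittaker function $W_f$ of $f\in I_\ff$. We do the same for $I'$, with $\psi^{-1}$.

Let $R$ be the group of upper triangular unipotent matrices in $H$. For any place $w$, consider the local integrals
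\[
Z_w(s,W,W')=\int_{R(F_w)\backslash H(F_w)}W(h)W'(h)|\det h|^{s-1/2}\,dh ,
\]
and put $L_w(s)=\prod_{i,k}L(s+u_i-t_k,\pi_{i,w}\times\rho_{k,w}^\vee)$.

Suppose that $w$ is finite. Then $I_w$ and $I'_w$ are standard modules. To see this, group the members of a datum according to their twist $u$. Each group induces an irreducible generic representation whose real exponents, in the sense of the Langlands classification, lie strictly between $u-\half$ and $u+\half$. By (A2), these exponents equal $u$ for all groups but one. So they are in decreasing order.

By \cite[(2.7), (9.4)]{JPSS}, the integrals $Z_w$ therefore span the fractional ideal of $\C[q_w^{s},q_w^{-s}]$ generated by $L_w(s)$. At an archimedean place, $Z_w/L_w$ is entire by \cite{Ja}. In both cases, let $Z_w^\circ$ be the value of $Z_w/L_w$ at $s=\half$. For normalized spherical vectors it equals $1$ at almost all places. The product $Z_\ff^\circ$ over the finite places is thus a non-zero $H(\A_\ff)$-invariant form on $I_\ff\times I'_\ff$.

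Given cocycles $z\in\cC$ and $z'\in\cC'$, restrict $z\wedge z'$ to $H(F_\infty)$. Apply $\prod_{w\mid\infty}Z_w^\circ$ and the pairing of $V$ with $V'$. The result is an invariant form of top degree, which we identify with a number $\wp(z,z')$.

\begin{theorem}[{Jin--Liu--Sun \cite[Theorem 1.6(b)]{JLS}}]\label{thm:JLS}
Over $\R$ or $\C$, consider irreducible generic cohomological representations of $\GL_N$ and $\GL_{N-1}$, not necessarily essentially tempered. Suppose that their coefficient modules admit a non-zero $\GL_{N-1}$-invariant pairing. Then the normalized Rankin--Selberg integral at $\half$ induces a non-zero bilinear form on their cohomology of lowest degree.
\end{theorem}

By Lemma~\ref{lem:arch} the theorem applies at each archimedean place, and $\wp$ is, up to sign, the product of these local forms. Hence
\[
\mathcal Z=\wp\otimes Z_\ff^\circ\colon\ \cH\times\cH'\longrightarrow\C
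\]
is a non-zero $H(\A_\ff)$-invariant form.

\subsection{Comparison}
We absorb in $\wp$ a non-zero constant which depends only on the Haar measures.

\begin{proposition}\label{prop:compare}
For all $x\in\cH^+$ and $y\in\cH'$ we have $\langle x,y\rangle=\Lambda(\tau,\sigma)\,\mathcal Z(\bar x,y)$.
\end{proposition}

\begin{proof}
Both sides are $H(F_v)$-invariant. The quotient of $\cH^+$ by $\{f^+:f\in\cH^0\}$ is negligible, by \eqref{eq:exact} and Propositions~\ref{prop:U} and~\ref{prop:lift}. By Lemma~\ref{lem:neg}, we may therefore assume $x=f^+$ with $f\in\cH^0$. Let $\eta$ be the Eisenstein differential form representing $y$. It is closed and of moderate growth.

The forms vanishing in a neighbourhood of $U_K$ also compute the relative cohomology. So we can write $\omega_f=\omega_0+d\theta$, where $\omega_0$ vanishes near $U_K$ and $\theta$ vanishes to infinite order along $U_K$. By definition,
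\[
\langle f^+,y\rangle=\operatorname{vol}(K')\int_{Y_{K'}}\mathrm i^*\omega_0\wedge\eta .
\]
Lemma~\ref{lem:closure} and its proof show that $\mathrm i^*\theta$, $\mathrm i^*d\theta$ and the coefficients of $\omega_f$ are rapidly decreasing on $H(F)\backslash H(\A)$. In the notation of that proof, they decrease faster than every power of $\min_jd_j/\max_jd_j$. Since $d_N=1$, this includes decay in the direction of the centre of $H$. Stokes' theorem on the complete manifold $Y_{K'}$ gives $\int d(\mathrm i^*\theta\wedge\eta)=0$. We may thus replace $\omega_0$ by $\omega_f$.

Expand the two forms in invariant frames. The integral becomes a linear combination of the values at $s=\half$ of the entire functions
\[
Z(s,\varphi,\varphi')=\int_{H(F)\backslash H(\A)}\varphi(h)\varphi'(h)|\det h|^{s-1/2}\,dh ,
\]
where $\varphi$ and $\varphi'$ are coefficients of $\omega_f$ and $\eta$. The weights in this combination are those which define $\wp$.

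The mirabolic subgroup of $G$ preserves the hyperplane spanned by $e_1,\dots,e_{N-1}$. It therefore carries each $\langle e_1,\dots,e_j\rangle$, $j<N$, to a special subspace. Since $f\in\cH^0$, the restriction of $\varphi$ to the adelic mirabolic subgroup is cuspidal. This is all that is needed for the Fourier expansion of Piatetski-Shapiro and Shalika:
\[
\varphi(h)=\sum_{\gamma\in R(F)\backslash H(F)}W_\varphi(\gamma h),\qquad h\in H(\A).
\]
The function $W_\varphi$ is bounded by a gauge, and $\varphi'$ has moderate growth. So for large $\Re s$ we may unfold, and we find
\[
Z(s,\varphi,\varphi')=\int_{R(\A)\backslash H(\A)}W_\varphi(h)W_{\varphi'}(h)|\det h|^{s-1/2}\,dh .
\]
For pure tensors this is $\prod_wL_w(s)$ times the finite product $\prod_wZ_w(s)/L_w(s)$. Both factors extend to entire functions. Evaluating at $s=\half$ proves the proposition.
\end{proof}

\subsection{Equivariance}

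\begin{theorem}\label{thm:main}
Let $a\in\Aut(\C)$.
\begin{enumerate}
\item If $(\tau,\sigma)$ is admissible, then $\Lambda(\tau,\sigma)=0$ if and only if $\Lambda(\ca\tau,\ca\sigma)=0$.
\item Let $\tau$ and $\sigma$ vary, with $I_\infty$ and $I'_\infty$ fixed. There are non-zero numbers $\kappa(\tau)$ and $\kappa'(\sigma)$ such that, whenever $(\tau,\sigma)$ is admissible,
\[
a\big(\Lambda(\tau,\sigma)\big)=\kappa(\tau)\,\kappa'(\sigma)\,\Lambda(\ca\tau,\ca\sigma).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Denote by $\mathcal Z_a$ and $\wp_a$ the forms attached to $(\ca\tau,\ca\sigma)$. By \eqref{eq:top} and Proposition~\ref{prop:compare},
\begin{equation}\label{eq:key}
a\big(\Lambda(\tau,\sigma)\,\mathcal Z(x,y)\big)=\Lambda(\ca\tau,\ca\sigma)\,\mathcal Z_a(ax,ay)
\end{equation}
for $y\in\cH'$ and $x$ in the image of $\cH^+\to\cH$. After applying $a^{-1}$, both sides are invariant bilinear forms on $\cH\times\cH'$. The cokernel of $\cH^+\to\cH$ is negligible. By Lemma~\ref{lem:neg}, equation \eqref{eq:key} holds for all $x\in\cH$. Since $\mathcal Z$ and $\mathcal Z_a$ are non-zero, (1) follows.

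We turn to (2). Choose eigenvectors $z\in\cC$ and $z'\in\cC'$ for the component groups such that $\wp(z,z')\ne0$. Let $z_a$ and $z'_a$ be eigenvectors with the same characters for the conjugate data. The archimedean representations of the conjugate data are determined by their coefficient modules and by these characters. So all four vectors may be chosen independently of $\tau$ and $\sigma$. By the multiplicity one statement in Lemma~\ref{lem:arch},
\[
a(z\otimes f)=z_a\otimes Tf,\qquad a(z'\otimes f')=z'_a\otimes T'f' ,
\]
where $T\colon I(\tau)_\ff\to I(\ca\tau)_\ff$ and $T'\colon I(\sigma^\vee)_\ff\to I(\ca\sigma^\vee)_\ff$ are $a$-linear equivariant bijections.

Let $t\in\widehat\Z^\times$ satisfy $a(\psi(x))=\psi(tx)$ for $x\in\A_\ff$. Put $d=\operatorname{diag}(t^{N-1},\dots,t,1)\in H(\A_\ff)$. If $W$ is a Whittaker function on $G(\A_\ff)$ or on $H(\A_\ff)$, then $W^a(g)=a(W(d^{-1}g))$ is a Whittaker function for the same character. By uniqueness,
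\[
(W_f)^a=\lambda(\tau)\,W_{Tf},\qquad(W_{f'})^a=\lambda'(\sigma)\,W_{T'f'},
\]
where the non-zero constants $\lambda(\tau)$ and $\lambda'(\sigma)$ each depend on only one datum.

At a finite place, $Z_w(s,W,W')$ is a Laurent series in $q_w^{1/2-s}$. Each coefficient is a finite rational linear combination of values of $WW'$. Translation by $d$ preserves the measure and $|\det|$. Hence replacing $(W,W')$ by $(W^a,W'^a)$ applies $a$ to the coefficients. The same is then true of $L_w$, which is the unique generator of the ideal of these integrals whose reciprocal is a polynomial with constant term $1$. Setting $q_w^{1/2-s}=1$, we obtain
\[
a\big(Z_\ff^\circ(f,f')\big)=\lambda(\tau)\lambda'(\sigma)\,Z_\ff^\circ(Tf,T'f').
\]
Insert this in \eqref{eq:key}, with $Z_\ff^\circ(f,f')\neq0$. The result is
\[
a\big(\Lambda(\tau,\sigma)\big)\,a\big(\wp(z,z')\big)\,\lambda(\tau)\lambda'(\sigma)
=\Lambda(\ca\tau,\ca\sigma)\,\wp_a(z_a,z'_a).
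\]
If $\wp_a(z_a,z'_a)\ne0$, this is (2). Otherwise all the numbers $\Lambda(\tau,\sigma)$ vanish, and (2) follows from (1).
\end{proof}

\section{Auxiliary representations}\label{s:aux}

\subsection{Elementary representations with given exponents}\label{ss:elem}
Consider a family $(x_\iota)$ of numbers in one class of $\half\Z/\Z$, depending only on $\iota|_{F_1}$.

Suppose that $F_1$ is CM and that $x_{\bar\iota}=-x_\iota$. The corresponding product of characters $(z/\bar z)^{x_\iota}$ is trivial on a subgroup of finite index of the units of $F_1$. It is therefore the archimedean component of a unitary Hecke character of $F_1$. Composing with the norm gives a regular character of $F$ with exponents $x_\iota$.

Suppose instead that $F_1$ is totally real and that all $x_\iota$ are positive. Then $F(\sqrt{-1})$ is a quadratic extension of $F$ containing the CM field $F_1(\sqrt{-1})$. It has a regular character whose exponents at the two extensions of $\iota$ are $x_\iota$ and $-x_\iota$. This character differs from its conjugate over $F$. Its automorphic induction is thus a regular cuspidal representation of $\GL_2(\A)$ with exponents $\{x_\iota,-x_\iota\}$. The single exponent $0$ is realized by any character of finite order.

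\subsection{Filling the gaps}
If $F_1$ is totally real, we assume in the next proposition that $\delta(\pi)=\half$ and $\delta(\rho)=0$. This loses nothing, since replacing $(\pi,\rho)$ by $(\rho^\vee,\pi^\vee)$ preserves both the $L$-function and the spacing condition.

\begin{proposition}\label{prop:fill}
Let $\pi$ and $\rho$ run over finite sets of regular representations, each set having fixed exponents, and suppose that the pairs $(\pi,\rho)$ are spaced. There are elementary representations $\alpha_i$ and $\beta_k$, a character $\xi$ of finite order, and $u\in\{0,\half\}$, all independent of $\pi$ and $\rho$, such that
\[
\tau=\big((\alpha_i,u+\half)_i,\ (\pi,u)\big),\qquad
\sigma=\big((\xi,u+1),\ (\rho,u),\ (\beta_k,u-\half)_k\big)
\]
is an admissible pair. The member $(\xi,u+1)$ is present only when $F_1$ is totally real and $m$ is even.
\end{proposition}

\begin{proof}
For each $\iota$ we construct a set $A_\iota$ in the class $\delta(\rho)$ and a set $B_\iota$ in the class $\delta(\pi)$. They will be the exponents of the $\alpha_i$ and of the $\beta_k$. Call the elements of $E_\iota(\pi)\cup A_\iota$ \emph{upper}. Call the elements of $E_\iota(\rho)\cup B_\iota$ \emph{lower}, together with the exponent $0$ of $\xi$ when it is present. We require two properties.
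\begin{enumerate}
\item[(a)] These numbers are distinct. In decreasing order they alternate between upper and lower, beginning and ending with an upper one. Their number $2N-1$ is independent of $\iota$.
\item[(b)] For $\epsilon=\pm1$, their strict order is unchanged if we add $\epsilon/2$ to the elements of $A_\iota$, add $-\epsilon/2$ to those of $B_\iota$, and add $\epsilon$ to the exponent of $\xi$.
\end{enumerate}

\emph{Suppose that $F_1$ is CM.} We work with the embeddings in one CM type of $F_1$, and change signs for their conjugates. Let $x>y$ be neighbours in $E_\iota(\pi)\cup E_\iota(\rho)$. If both belong to $E_\iota(\pi)$, put $x-1$ in $B_\iota$. If both belong to $E_\iota(\rho)$, put $x-1$ in $A_\iota$. The sequence now alternates. Since $x-y\ge2$, the numbers $x-1\pm\half$ lie strictly between $y$ and $x$.

Prolong the sequence at its ends by further elements of $A_\iota$ and $B_\iota$, keeping the alternation, with each new term at distance at least $2$ from the previous one. We can stop with upper terms at both ends and with a length independent of $\iota$. Then (a) and (b) hold.

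\emph{Suppose that $F_1$ is totally real.} The sets of exponents are now symmetric about $0$. Make the same insertions for the neighbours $x>y\ge0$, and reflect them. If $m$ is odd, then $0\in E_\iota(\rho)$ and the sequence alternates.

If $m$ is even, insert the exponent $0$ of $\xi$. Let $x$ be the least positive element of $E_\iota(\pi)\cup E_\iota(\rho)$, so that $x$ and $-x$ are neighbours. If $x\in E_\iota(\pi)$, the spacing condition gives $x\ge\frac32$. So $\pm1$ lies strictly between $-x$ and $x$, as required. If $x\in E_\iota(\rho)$, it gives $x\ge2$, and we put $1$ and $-1$ in $A_\iota$. The middle of the sequence is then $x>1>0>-1>-x$. After the shifts in (b) it becomes
\[
x>\tfrac32>1>-\half>-x\qquad\text{or}\qquad x>\half>-1>-\tfrac32>-x .
\]
Finally, prolong the sequence symmetrically at its ends as before. Again (a) and (b) hold.

In both cases the cardinalities of $A_\iota$ and $B_\iota$ are independent of $\iota$. By \S\ref{ss:elem}, there are elementary representations $\alpha_i$ and $\beta_k$ whose exponents make up these sets. Choose $u$ with $\delta(\pi)+u\equiv\frac{N-1}2$ modulo $\Z$. By (a) and (b), $\tau$ and $\sigma$ are data satisfying (A1). They clearly satisfy (A2).

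It remains to arrange (A3). Take a finite place $v$ at which all our representations are unramified. There are Hecke characters of finite order which are unramified at $v$ and take any prescribed root of unity as their value on a uniformizer. Twisting by them does not change exponents.

First twist $\xi$ and the $\beta_k$ so that the Satake eigenvalues of $\xi[1]$ and $\beta_k[-\half]$ at $v$ avoid those of all the $\pi[\pm\half]$. Then twist the $\alpha_i$ so that the eigenvalues of $\alpha_i[u+\half\pm\half]$ avoid those of all the $I(\sigma)_v$. Each step excludes only finitely many roots of unity. Now (A3) holds for the $\alpha_i$ by construction, and it holds for $\pi$ by \eqref{eq:JS}.
\end{proof}

\section{The final argument}

\subsection{Spaced pairs}\label{ss:AB}
We prove Theorems~\ref{thm:A} and~\ref{thm:B}. Apply Proposition~\ref{prop:fill} to the sets $\{\pi,\pi'\}$ and $\{\rho,\rho'\}$; for Theorem~\ref{thm:A}, take $\pi'=\pi$ and $\rho'=\rho$. The factors of \eqref{eq:Lambda} are evaluated at the following points.
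\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 &\rho&\beta_k&\xi\\ \hline
\pi&\half&1&-\half\\
\alpha_i&1&\frac32&0
\end{array}
\]
Only the first entry lies in the open critical strip. By (F1), all the other factors are finite and non-zero. None of them involves both $\pi$ and $\rho$. Therefore
\[
\Lambda(\tau,\sigma)=e(\pi)\,e'(\rho)\,L(\half,\pi\times\rho^\vee)
\]
with non-zero numbers $e(\pi)$ and $e'(\rho)$. The same reasoning gives a formula of this form for $(\ca\tau,\ca\sigma)$. Theorem~\ref{thm:A} now follows from Theorem~\ref{thm:main}(1).

The four pairs under consideration have the same $I_\infty$ and the same $I'_\infty$. By Theorem~\ref{thm:main}(2), there are non-zero numbers $C(\pi)$, $C(\pi')$, $C'(\rho)$ and $C'(\rho')$, depending on $a$, such that
\[
a\big(L(\half,\pi\times\rho^\vee)\big)=C(\pi)\,C'(\rho)\,L(\half,\ca\pi\times\ca\rho^\vee),
\]
and likewise for the other three pairs. These constants cancel in the cross ratio, which proves its equivariance. Each of the four representations is fixed by a subgroup of finite index in $\Aut(\C)$ \cite[Th\'eor\`eme 3.13]{Cl}. So the cross ratio has finitely many conjugates, and it is algebraic. This proves Theorem~\ref{thm:B}.

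\subsection{Arbitrary weights}\label{ss:D}
We prove Theorem~\ref{thm:D}. Let $(\pi,\rho)$ be any odd pair with $L(\half,\pi\times\rho^\vee)\ne0$. Choose $M$ in the class $\delta(\pi)$, larger than the absolute values of all the exponents, and put $N=2M+1$. By \S\ref{ss:elem}, there are elementary representations $\alpha_i$ whose exponents complete each $E_\iota(\pi)$ to $\{M,M-1,\dots,-M\}$. Likewise there are elementary $\beta_k$ completing each $E_\iota(\rho)$ to $\{M-\half,\dots,\half-M\}$.

We may multiply each character used here by a character of finite order, over $F$ or over $F(\sqrt{-1})$. The product of a cuspidal representation with a dihedral one has the $L$-function of a character twist of its quadratic base change \cite{AC}. So the hypothesis NV allows us first to make every $L(\half,\pi\times\beta_k^\vee)$ non-zero. It then allows us to make every $L(\half,\alpha_i\times\rho^\vee)$ and every $L(\half,\alpha_i\times\beta_k^\vee)$ non-zero.

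Let $\tau$ consist of $\pi$ and the $\alpha_i$, and let $\sigma$ consist of $\rho$ and the $\beta_k$, with all twists equal to $0$. Conditions (A1) and (A2) are clear, and (A3) follows from \eqref{eq:JS}. We have $\Lambda(\tau,\sigma)\ne0$. By Theorem~\ref{thm:main}(1), $\Lambda(\ca\tau,\ca\sigma)\ne0$. All its factors are finite, so $L(\half,\ca\pi\times\ca\rho^\vee)\ne0$. Applying this to $(\ca\pi,\ca\rho)$ and $a^{-1}$ gives the converse, and Theorem~\ref{thm:D} follows.

\end{document}
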